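\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\mA}{{\mathcal A}}
\newcommand{\mH}{{\mathcal H}}
\newcommand{\mI}{{\mathcal I}}
\newcommand{\mM}{{\mathcal M}}
\newcommand{\mS}{{\mathcal S}}
\newcommand{\nul}{\textsf{N}}
\newcommand{\ran}{\textsf{R}}
\newcommand{\dom}{\textsf{D}}
\newcommand{\ta}{{\scriptscriptstyle\parallel}}
\newcommand{\tb}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{\langle #1\rangle_{q,Q}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
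\DeclareMathOperator{\dist}{dist}

\title[Perturbations that are small in the mean]
{Solvability of elliptic systems under perturbations that are small in the mean}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For divergence form elliptic systems with complex, transversally independent
coefficients $A$, we show that $L_2$ well posedness of the Dirichlet, Neumann and
regularity problems can be tested one cube at a time. It suffices that on each cube
$A$ is close in the mean to some matrix for which the problem is well posed with a
given bound. In particular all three problems are well posed when $A$ has small BMO
norm, or when on each cube it is close in the mean to a Hermitean, block or constant
matrix. We also determine, up to the endpoints, the range of fractional Sobolev
spaces in which well posedness is guaranteed by the angle of accretivity alone.
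\end{abstract}
\maketitle

\section{Introduction}

Let $A(x)$ be a bounded, measurable and strictly accretive complex matrix on $\R^n$,
$n\ge1$, and consider the equation, or system of $m$ equations,
\begin{equation}\label{eq:pde}
  \divv_{t,x}A(x)\nabla_{t,x}U(t,x)=0
\end{equation}
in the half space $\R^{1+n}_+=\{t>0\}$. We study three boundary value problems (BVPs).
\begin{itemize}
\item (Dir-$A$): the trace $U(0,\cdot)\in L_2$ is prescribed.
\item (Neu-$A$): the conormal derivative $-(A\nabla_{t,x}U)_0(0,\cdot)\in L_2$ is prescribed.
\item (Reg-$A$): the tangential gradient $\nabla_xU(0,\cdot)\in L_2$ is prescribed.
\end{itemize}
For real symmetric equations these were solved by Jerison and Kenig~\cite{JK} and by
Kenig and Pipher~\cite{KP}. Without symmetry they can fail, as the examples of Kenig,
Koch, Pipher and Toro~\cite{KKPT} show. Following \cite{FJK,AAAHK,AAH}, Auscher,
Axelsson and McIntosh~\cite{AAM} proved for general systems that the matrices for
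which one of the problems is well posed form an open subset of $L_\infty$, and that
this set contains the Hermitean, block and constant matrices.

Auscher, McIntosh and Mourgoglou~\cite{AMM} later added block triangular matrices,
with one triangular shape for each problem, and Auscher and Axelsson~\cite{AA} allowed
$t$-dependent perturbations of small Carleson norm. For real equations, Hofmann, Kenig,
Mayboroda and Pipher~\cite{HKMP1,HKMP2} solved the Dirichlet and regularity problems in
$L_p$ for some $p$ depending on the ellipticity. Mourgoglou~\cite{Mo} has recently shown
that the Neumann problem may then fail for every $p$. Stability for other spaces of
data is treated by Barton~\cite{Ba} and by Amenta and Auscher~\cite{AmA}. For two
$t$-independent matrices, all the perturbation theorems just mentioned require the
difference to be small in $L_\infty$.

Our main result, Theorem~\ref{thm:main}, relaxes this requirement in two ways. The
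supremum is replaced by averages over cubes, and the unperturbed matrix is allowed to
depend on the cube. If $\mathcal G$ is any family of uniformly elliptic matrices for
which one of the BVPs is well posed with a common bound, then that BVP is well posed
for $A$ as soon as
$$
  \sup_Q\ \inf_{A'\in\mathcal G}\ \fint_Q|A-A'|
$$
is small. No relation is required between the matrices used on different cubes. When
$\mathcal G$ has a single element, this is the openness theorem of \cite{AAM}.

Taking the constant matrices for $\mathcal G$, we find that all three BVPs are well
posed when $A$ has small BMO norm. For example, let $\Gamma$ be a Lipschitz curve which
is dense in the set of all constant matrices with given ellipticity bounds. Then
$A(x)=\Gamma(\delta\log|x|)$ is admissible for small $\delta>0$. Its essential range is
that whole set, so no condition on the values of $A$ alone could distinguish it from
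the counterexamples. Taking multiples of Hermitean matrices for $\mathcal G$, we may
treat $A=aH$, where $H$ is Hermitean and merely measurable and $a$ is a complex function
of small BMO norm. The type of the comparison matrix may also change with the position
and size of the cube.

Small mean oscillation is a familiar hypothesis in neighbouring problems. It appears
for square roots in Auscher and Tchamitchian~\cite{AT}. Maz'ya, Mitrea and
Shaposhnikova~\cite{MMS} use it for data of fractional smoothness $0<s<1$, whereas our
problems are the endpoints $s=0,1$. Mar\'in, Martell and D., I.\ and M.~Mitrea~\cite{M5}
impose it on the normal of the domain, for certain constant coefficient systems. The
small Carleson condition of Dindo\v s, Pipher and Rule~\cite{DPR} does give endpoint
results for real equations, but it asks that the oscillation be square summable over
the scales, which a BMO bound does not provide. To our knowledge, already the BMO case of
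Theorem~\ref{thm:main} is new.

We next describe the method. As in \cite{AAM}, the traces of solutions form the range
of a Hardy projection $E_B$ in the functional calculus of a first order operator $DB$.
Openness in $L_\infty$ comes from the analytic dependence of $E_B$ on $B$, which gives
no smallness when $B$ is changed by a large amount on a small set. Our substitute is
Theorem~\ref{thm:hardy}: on bounded functions, $E_B$ depends \emph{uniformly}
continuously on $B$ for local convergence in the mean. We prove this by running the
$T(b)$ argument from the solution of the Kato problem \cite{AHLMT,AKM,AAM2} on a
difference of two operators, keeping track of smallness. We also show that commutators
of $E_B$ with cutoff functions improve integrability. A good-$\lambda$ argument, modelled
on those of Caffarelli and Peral~\cite{CP}, Shen~\cite{Sh} and Auscher, Coulhon, Duong
and Hofmann~\cite{ACDH}, then assembles the local comparisons into a global estimate.

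Finally, in Section~\ref{sec:frac} we ask what remains of the Hermitean case when no
smallness is assumed. For every $A$ the Dirichlet problem is well posed in $\dot H^s$,
and the Neumann problem in $\dot H^{s-1}$, for $s$ in an unspecified neighbourhood of
$1/2$; see \cite{AMM,AmA}. We show that the angle of accretivity $\theta$ gives the range
$\theta/\pi<s<1-\theta/\pi$, and that neither number can be improved.

\section{Notation and results}\label{sec:results}

Vectors in $\C^{(1+n)m}$ are split as $f=(f_0,f_\ta)$ with $f_0\in\C^m$ and
$f_\ta\in\C^{nm}$. We write $L_p=L_p(\R^n;\C^{(1+n)m})$, $\|\cdot\|=\|\cdot\|_2$ and
$\tb{g_t}^2=\int_0^\infty\|g_t\|^2\,dt/t$. Cubes have sides parallel to the axes, centre
$c_Q$ and side length $\ell(Q)$. The Hardy--Littlewood maximal operator is $\mM$, and
$\mM_qf=(\mM|f|^q)^{1/q}$. Let
$$
  D=\begin{bmatrix}0&\divv_x\\-\nabla_x&0\end{bmatrix},\qquad
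  N=\begin{bmatrix}-I&0\\0&I\end{bmatrix},\qquad
  \mH=\overline{\ran(D)}=\{f\in L_2:\curl_xf_\ta=0\},
$$
and let $P$ be the orthogonal projection onto $\mH$. For $0<\kappa\le1$, we denote by
$\mA_\kappa$ the set of measurable matrix functions with
$$
  \|A\|_\infty\le1/\kappa,\qquad \re(Af,f)\ge\kappa\|f\|^2\quad\text{for all }f\in\mH.
$$
This set is convex, and is invariant under adjoints, translations and dilations. Unless
otherwise stated, implicit constants depend only on $n$, $m$, $\kappa$ and the exponents
involved.

We use the notion of well posedness from \cite[Definition 2.1]{AAM}.

\begin{defn}
The problem (Neu-$A$) or (Reg-$A$) is \emph{well posed} if for each datum there is exactly
one $F=\nabla_{t,x}U\in C^1(\R_+;L_2)$, with $U$ solving \eqref{eq:pde}, which in $L_2$
tends to $0$ as $t\to\infty$ and to a limit satisfying the boundary condition as $t\to0$.

The problem (Dir-$A$) is \emph{well posed} if for each datum $u$ there is exactly one
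solution $U\in C^1(\R_+;L_2)$ with $\nabla_xU\in C^0(\R_+;L_2)$ such that, in $L_2$,
$U_t\to u$ as $t\to0$, $U_t$ and $\nabla_{t,x}U_t$ tend to $0$ as $t\to\infty$, and the
improper integral $\int_0^\infty\nabla_xU_t\,dt$ converges.
\end{defn}

These solutions have square function and non-tangential maximal estimates by
\cite[Theorem 2.3, Corollary 2.4]{AAM}. We shall use the following known facts.

\begin{itemize}
\item[(F1)] If $A\in\mA_\kappa$, then $A_{00}$ is pointwise strictly accretive and
$$
  \hat A:=\begin{bmatrix}I&0\\A_{\ta0}&A_{\ta\ta}\end{bmatrix}
  \begin{bmatrix}A_{00}&A_{0\ta}\\0&I\end{bmatrix}^{-1}
$$
belongs to $\mA_{\kappa'}$ with $\kappa'=\kappa'(\kappa)$ \cite[Proposition 3.2]{AAM}. The
formula shows that $|\hat A-\hat A'|\lesssim|A-A'|$ pointwise for $A,A'\in\mA_\kappa$.

\item[(F2)] If $B\in\mA_\kappa$, then $L_2=\mH\oplus\nul(DB)$, and $DB$ is bisectorial with
a bounded holomorphic functional calculus on a double sector around the real axis. If
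$|\psi(z)|\le c\min(|z|,|z|^{-1})^{1/2}$ there, then $\tb{\psi(tDB)f}\lesssim c\|f\|$. With
$$
  R^B_t=(I+itDB)^{-1},\qquad \psi_0(z)=\frac z{1+z^2},\qquad Q_t^B=\psi_0(tDB),
$$
we have $\tb{Q^B_tf}\approx\|f\|$ on $\mH$. See \cite{AKM} and \cite[Section 3]{AAM}. The
\emph{Hardy projection} is $E_B=\chi^+(DB)$, extended by zero on $\nul(DB)$, where
$\chi^+$ is the indicator function of $\{\re z>0\}$.

\item[(F3)] For all $j\ge0$, real $t\ne0$ and sets $Y,Z\subset\R^n$, we have
$\|1_YR_t^B1_Z\|_{2\to2}\lesssim_j(1+\dist(Y,Z)/|t|)^{-j}$ \cite[Section 5]{AAM2}.

\item[(F4)] Let $\pi_{\rm Neu}=\frac12(I-N)P$ and $\pi_{\rm Reg}=\frac12(I+N)P$. For
$X={\rm Neu},{\rm Reg}$, the problem ($X$-$A$) is well posed if and only if
\begin{equation}\label{eq:iso}
  \pi_X:\ran(E_{\hat A})\longrightarrow\ran(\pi_X)
\end{equation}
is an isomorphism. Here $\ran(E_{\hat A})$ is the space of traces of the conormal gradients
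$((A\nabla_{t,x}U)_0,\nabla_xU)$. Moreover (Dir-$A$) is well posed if and only if (Reg-$A^*$)
is. See \cite[Section 4]{AAM}.

\item[(F5)] All three problems are well posed if $A$ is Hermitean, constant or of block
form $A_{0\ta}=0=A_{\ta0}$. If $A$ can be joined to $I$ by an $L_\infty$-continuous path along
which a problem is well posed, then its solutions agree with the Lax--Milgram solutions for
\emph{good} data, meaning $u\in H^1$, or Neumann data $\divv_xw\in L_2$ with $w\in L_2$. See
\cite[Theorems 2.2 and 5.3]{AAM}.
\end{itemize}

Let $M_X(A)$ be the norm of the inverse of \eqref{eq:iso}, or $\infty$ if there is no
inverse, and set $M_{\rm Dir}(A)=M_{\rm Reg}(A^*)$. In all three cases, well posedness means
that $M_X(A)<\infty$. The following main result is proved in Section~\ref{sec:bvp}.

\begin{thm}\label{thm:main}
Given $n,m,\kappa$ and $M<\infty$, there are $\epsilon>0$ and $M'<\infty$ with the following
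property. Let $X$ be one of ${\rm Dir}$, ${\rm Neu}$, ${\rm Reg}$, and let $A\in\mA_\kappa$.
Suppose that for every cube $Q\subset\R^n$ there is $A^Q\in\mA_\kappa$ with
$$
  M_X(A^Q)\le M\qquad\text{and}\qquad\fint_Q|A-A^Q|\le\epsilon.
$$
Then {\rm(}$X$-$A${\rm)} is well posed, and $M_X(A)\le M'$.
\end{thm}

\begin{cor}\label{cor:classes}
There is $\epsilon=\epsilon(n,m,\kappa)>0$ such that all three problems are well posed for
$A\in\mA_\kappa$, provided that for every cube $Q$ we have $\fint_Q|A-A^Q|\le\epsilon$ for
some $A^Q\in\mA_\kappa$ which is
\begin{itemize}
\item[{\rm(i)}] a constant complex multiple of a Hermitean matrix function, or
\item[{\rm(ii)}] of block form, or
\item[{\rm(iii)}] constant.
\end{itemize}
In particular this holds if $\|A\|_{BMO}:=\sup_Q\fint_Q|A-\fint_QA|\le\epsilon$. For good
data the solutions are the Lax--Milgram solutions.
\end{cor}

Some smallness is necessary, since there are accretive matrices for which the problems are
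not well posed. The main ingredient of Theorem~\ref{thm:main} is the next result, proved in
Section~\ref{sec:cont}. Its point is that $\delta$ and $\rho$ depend on neither of the two
matrices.

\begin{thm}\label{thm:hardy}
Given $n,m,\kappa$ and $\eta>0$, there are $\delta>0$ and $\rho\ge1$ such that, if
$B,G\in\mA_\kappa$ and $\fint_{\rho Q}|B-G|\le\delta$ for a cube $Q$, then
$$
  \|E_Bf-E_Gf\|_2\le\eta|Q|^{1/2}\|f\|_\infty\qquad\text{for all $f$ supported in $Q$.}
$$
\end{thm}

To state the last result, let $\Lambda_A:\dot H^{1/2}\to\dot H^{-1/2}$ be the
Dirichlet-to-Neumann map. Thus $(\Lambda_Au,v)=\iint(A\nabla_{t,x}U,\nabla_{t,x}V)$, where $U$
is the Lax--Milgram solution with trace $u$ and $V$ is any finite energy extension of $v$. It is
bounded and coercive, uniformly for $A\in\mA_\kappa$, and $\Lambda_A^*=\Lambda_{A^*}$.

\begin{thm}\label{thm:sector}
Let $0<\theta<\pi/2$. If $A\in\mA_\kappa$ and $|\arg(Af,f)|\le\theta$ for all non-zero
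$f\in\mH$, then $\Lambda_A$ and $\Lambda_A^{-1}$ extend to mutually inverse isomorphisms
between $\dot H^s$ and $\dot H^{s-1}$ whenever
$$
  \theta/\pi<s<1-\theta/\pi.
$$
For each $s\in(0,1)$ outside $[\theta/\pi,1-\theta/\pi]$, either of the two operators can be
unbounded, even for real $A$ and $n=m=1$.
\end{thm}

We do not decide the two endpoints.

\section{Hardy projections and commutators}\label{sec:comm}

In this section we fix $B\in\mA_\kappa$, write $R_t=R^B_t$ and $E=E_B$, and prove the
commutator estimate of Proposition~\ref{prop:comm}. Boundedness of the functional calculus on
$L_p$ for $p$ near $2$ is known; see Hyt\"onen and McIntosh~\cite{HM} and Auscher and
Stahlhut~\cite{AS}. We obtain it along the way, with the uniformity in $B$ that we need. All
$L_p$ bounds refer to the action on $L_2\cap L_p$.

We use the following device, which goes back to Meyers~\cite{Me}. Let $T$ be bounded on $L_p$
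for $p$ near $2$, with $\|T\|_{2\to2}<1$. By the Riesz--Thorin theorem, $\|T\|_{p\to p}<1$ on a
smaller interval around $2$, and there $(I-T)^{-1}$ is bounded. If $V$ is bounded on $L_p$ for
$p$ near $2$ and strictly accretive on $L_2$, this applies to $T=I-V/a$ with $a$ large, and shows
that $V^{-1}$ is bounded for $p$ near $2$. The intervals and bounds depend only on the
constants in the hypotheses.

Let $C_B=(PBP+I-P)^{-1}$. Then $\Pi_B=C_BPB$ is the projection onto $\mH$ along $\nul(DB)$.
Since $NDN=-D$, we also have
\begin{equation}\label{eq:hodge}
  \Pi_B=E_B+NE_{NBN}N,\qquad P=E_I+NE_IN.
\end{equation}
For $u\in\dom(D)$ we have $Du=DBC_BPu$, and therefore
\begin{equation}\label{eq:RD}
  R_t(itDu)=(I-R_t)C_BPu.
\end{equation}

\begin{lem}\label{lem:meyers}
There is an interval $\mI=(p_0',p_0)$ containing $2$, depending only on $n,m,\kappa$, such
that $C_B$, $\Pi_B$ and $R_t$ are uniformly bounded on $L_p$ for $p\in\mI$. For $q\le p$ in
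$\mI$ we have $\sigma:=n(1/q-1/p)\le1/2$ and $\|R_tP\|_{q\to p}\lesssim|t|^{-\sigma}$.
\end{lem}

\begin{proof}
Since $P$ is bounded on $L_p$ for $1<p<\infty$, the device gives the claims for $C_B$ and
$\Pi_B$. As $C_B$ is strictly accretive, we can fix $a>0$ with $\|I-C_B/a\|_{2\to2}<1$
uniformly in $B$. If $f\in\mH$, then $R_tf\in\mH$ and $(C_B+itD)C_B^{-1}R_tf=f$. Hence
$$
  R_tP=C_B\big(I-(a+itD)^{-1}(a-C_B)\big)^{-1}(a+itD)^{-1}P.
$$
The operator
$$
  (a+itD)^{-1}=a^{-1}(I-P)+(a-itD)(a^2-t^2\Delta)^{-1}P
$$
has norm at most $1/a$ on $L_2$, and is uniformly bounded on $L_p$ by Mikhlin's theorem. So the
device bounds the middle factor of $R_tP$ for $p$ near $2$. Shrink $\mI$ so that $\sigma\le1/2$.
Sobolev's inequality then gives $\|(a+itD)^{-1}P\|_{q\to p}\lesssim|t|^{-\sigma}$. Finally,
$R_t=R_tP\Pi_B+I-\Pi_B$.
\end{proof}

For each cube fix a smooth $\varphi_Q$ with $1_Q\le\varphi_Q\le1_{2Q}$ and
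$|\nabla\varphi_Q|\lesssim1/\ell(Q)$, and put
$$
  \av f=\sup_{j\ge0}\Big(\fint_{2^jQ}|f|^q\Big)^{1/q}.
$$
By a \emph{resolvent polynomial of scale $t$} we mean a polynomial in operators $R_s$ with
$|s|\le t$. Implicit constants may depend on the polynomial, but not on the parameters $s$. Such
operators and their adjoints satisfy the bound in (F3).

\begin{lem}\label{lem:poly}
Let $q\le2\le p$ be in $\mI$ and let $\ell(Q)=1$. If $K$ or $K^*$ is a resolvent polynomial of
scale $t$, then
$$
  \|[\varphi_Q,K]f\|_p\lesssim\max(t^{1/2},t^{n+1})\av f.
$$
\end{lem}

\begin{proof}
Write $\varphi=\varphi_Q$. Then $[D,\varphi]$ is a bounded multiplication operator, and
$[\varphi,R_s]=isR_s[D,\varphi]BR_s$. On $\Pi_Bf$ the right hand resolvent maps $L_q$ to $L_p$.
On $f'=f-\Pi_Bf$ the left hand one does, because $R_sf'=f'$ and
$[D,\varphi]Bf'=D(\varphi Bf')\in\mH$. Thus $\|[\varphi,R_s]\|_{q\to p}\lesssim|s|^{1-\sigma}$.
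Leibniz' rule and duality give
\begin{equation}\label{eq:global}
  \|[\varphi,K]\|_{q\to p}\lesssim\max(t^{1/2},t),
\end{equation}
which takes care of $1_{4Q}f$.

For $j\ge2$ let $Z_j=2^{j+1}Q\setminus2^jQ$, so that $[\varphi,K]1_{Z_j}=\varphi K1_{Z_j}$.
Interpolate between (F3) and \eqref{eq:global}, the latter for exponents slightly further from
$2$. This gives
$$
  \|[\varphi,K]1_{Z_j}f\|_p\lesssim\max(1,t)\min(1,2^{-j}t)^{n+1}\,2^{jn}\av f.
$$
The sum over $j$ is $\lesssim t^{n+1}\av f$.
\end{proof}

The next lemma is a variant of the good-$\lambda$ inequalities in \cite{CP,Sh,ACDH}. Infima of
functions are essential infima.

\begin{lem}\label{lem:real}
Let $1\le r<p<\infty$ and $0\le g,h\in L_r$. Suppose that on each dyadic cube $Q$ we have
$|f|\le u_Q+v_Q$, where $u_Q,v_Q\ge0$ and
$$
  \Big(\fint_Qu_Q^p\Big)^{1/p}\le\inf_Qg,\qquad\fint_Qv_Q\le\inf_Qh.
$$
Then $\|f\|_r\le2^{n+3}L^{1-p/r}\|g+L^{p-1}h\|_r$ for every $L\ge1$.
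\end{lem}

\begin{proof}
Let $w=g+L^{p-1}h$ and $\Omega=\{w>\lambda\}$ with $\lambda>0$. Lebesgue differentiation shows
that $|f|\le w$ almost everywhere. The maximal dyadic cubes $Q'$ with $|Q'\cap\Omega|>|Q'|/2$
cover almost all of $\Omega$, and have total measure at most $2|\Omega|$. The parent $Q$ of such a
cube has $\inf_Qw\le\lambda$. By Chebyshev's inequality, each of $u_Q$ and $v_Q$ exceeds $L\lambda$
on a subset of $Q$ of measure at most $L^{-p}|Q|$. Hence
$$
  |\{|f|>2L\lambda\}|\le2^{n+2}L^{-p}|\{w>\lambda\}|.
$$
Multiply by $\lambda^{r-1}$ and integrate.
\end{proof}

\begin{prop}\label{prop:comm}
Let $T$ be $E_B$ or $E_B^*$. Then $T$ is bounded on $L_p$ for $p\in\mI$. There is an operator
$T^\flat$, bounded on the same spaces, such that for all $q\le2\le p$ in $\mI$ and all cubes $Q$,
$$
  \|[\varphi_Q,T]f\|_p\lesssim|Q|^{1/p}\big(\av f+\av{T^\flat f}\big)
  \lesssim|Q|^{1/p-1/q}\|f\|_q.
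$$
\end{prop}

\begin{proof}
The second inequality follows from the boundedness of $T^\flat$. For the first we may assume
$\ell(Q)=1$ by scaling, and we write $\varphi=\varphi_Q$.

(i) Let $K$ be a polynomial without constant term in $R_1$, or in $R_{-1}$. We claim that
\begin{equation}\label{eq:smooth}
  \|Kg\|_p\lesssim\|g\|_q,\qquad\|\varphi Kg\|_p\lesssim\av g\qquad\text{for }g\in\mH.
\end{equation}
The first bound follows from Lemma~\ref{lem:meyers}. For the second, write $g_\ta=\nabla v$ with
$\int_{2Q}v=0$. Then $\varphi g=g'+g''$, where $g'=(\varphi g_0,\nabla(\varphi v))\in\mH$ and
$g''=(0,-v\nabla\varphi)$. The Sobolev--Poincar\'e inequality gives
$\|g'\|_q+\|g''\|_p\lesssim\av g$. Since $\varphi Kg=[\varphi,K]g+Kg'+Kg''$, the claim follows from
Lemma~\ref{lem:poly}.

(ii) Let $J=n+2$. Choose $\alpha,\beta>0$ so that $r=\alpha\psi_0^{2J}+\beta\psi_0^{2J+1}$
satisfies $\int_0^\infty r(tz)\,dt/t=\chi^+(z)$, which is possible as the first term is even and
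the second is odd. With $r_t=r(tDB)$ we then have $E=\int_0^\infty r_t\,dt/t$ strongly in $L_2$.
In the manner of Blunck and Kunstmann~\cite{BK}, put $W=(I-R_1)^J=(iDBR_1)^J$ and write
\begin{equation}\label{eq:four}
  E=\int_0^1r_t\frac{dt}t-\int_0^1(I-W)r_t\frac{dt}t+\int_1^\infty Wr_t\frac{dt}t+(I-W)E.
\end{equation}
The rational functions $r(z)$, $r(z)/z$ and $z^Jr(z)$ vanish at infinity and have poles only at
$\pm i$. Also, $DB(I-W)$ is a polynomial in $R_1$. It follows that $r_t$ is a resolvent polynomial
of scale $t$, that $t^{-1}(I-W)r_t$ is one of scale $1$ for $t\le1$, and that $t^JWr_t$ is one of
scale $t$ for $t\ge1$.

Lemma~\ref{lem:poly} bounds the commutators of $\varphi$ with the three integrands by $t^{1/2}$,
$t$ and $t^{-1}$ times $\av f$, and these bounds are integrable. To the last term of
\eqref{eq:four} we apply \eqref{eq:smooth}. The result is
\begin{equation}\label{eq:prelim}
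  \|[\varphi,E]f\|_p\lesssim\av f+\av{Ef}+\|E(\varphi f)\|_q.
\end{equation}

(iii) Let $2<s<p$ be in $\mI$, and suppose that $f,Ef\in L_2\cap L_s$. On any cube $Q$ we have
$Ef=[\varphi_Q,E]f+E(\varphi_Qf)$. By the rescaled form of \eqref{eq:prelim} with $q=2$,
Lemma~\ref{lem:real} applies to $Ef$ with $g=c(\mM_2f+\mM_2Ef)$ and $h=c\mM_2f$. Hence
$$
  \|Ef\|_s\lesssim L^{1-p/s}\big(\|Ef\|_s+L^{p-1}\|f\|_s\big),
$$
and a large $L$ gives $\|Ef\|_s\lesssim\|f\|_s$. For general $f\in L_2\cap L_s$, apply this to
$R_tf$, noting that $ER_tf=R_tPEf\in L_s$. Then let $t\to0$ and use Fatou's lemma.

(iv) For $f\in L_2$ we have $f-B^*C_{B^*}Pf\in\nul(D)$. Together with
$r(tB^*D)B^*=B^*r(tDB^*)$, this shows that
$$
  E_B^*=B^*E_{B^*}C_{B^*}P.
$$
By (iii) applied to $B^*$, the operator $E_B^*$ is bounded for $s>2$ in $\mI$. By duality both $E_B$
and $E_B^*$ are bounded for all $s\in\mI$. Now \eqref{eq:prelim} proves the proposition for
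$T=E_B$, with $T^\flat=E_B$.

For $T=E_B^*$, let $T^\flat=E_{B^*}C_{B^*}P$ and take adjoints in \eqref{eq:four}. The three integrals
are estimated as before. The last term becomes $B^*KT^\flat$, where $K$ is a polynomial in
$R_{-1}^{B^*}$ without constant term. Since $B^*$ commutes with $\varphi$ and $T^\flat$ maps into
$\mH$, this term is covered by \eqref{eq:smooth} for $B^*$.
\end{proof}

\section{Dependence of the Hardy projections on the coefficients}\label{sec:cont}

In this section we prove Theorem~\ref{thm:hardy}. Throughout, $B_k,G_k\in\mA_\kappa$ are sequences
with
\begin{equation}\label{eq:seq}
  B_k-G_k\to0\quad\text{in }L_1^{\rm loc}(\R^n).
\end{equation}
Neither sequence is assumed to converge. All limits are for $k\to\infty$, and we often omit the
index on $B$ and $G$.

\begin{defn}
A sequence $(f_k)$ is \emph{simple} if it is uniformly bounded and supported in a fixed ball. It is
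\emph{tame} if for each $\delta>0$ there is a simple sequence $(f_k')$ with
$\sup_k\|f_k-f_k'\|\le\delta$.
\end{defn}

A sequence is tame if it is bounded in $L_p$ for some $p>2$ and has uniformly small $L_2$ tails. If
$(f_k)$ is tame, and $b_k$ is uniformly bounded and tends to $0$ locally in measure, then
$\|b_kf_k\|\to0$.

\begin{lem}\label{lem:tame}
Let $(f_k)$ be tame and let $(t_k)$ be a bounded real sequence. Then $R^G_{t_k}f_k$, $E_Gf_k$ and
$\Pi_Gf_k$ are tame, and $\|(R^B_{t_k}-R^G_{t_k})f_k\|\to0$.
\end{lem}

\begin{proof}
For the first claim we may take $(f_k)$ simple. The images are bounded in $L_p$ for $p\in\mI$. For
the resolvent, the tails are small by (F3). If $Q$ is a large cube containing the supports and
$q<2$ is in $\mI$, then
$$
  \|(1-\varphi_Q)E_Gf_k\|=\|[\varphi_Q,E_G]f_k\|\lesssim|Q|^{1/2-1/q}\|f_k\|_q
$$
by Proposition~\ref{prop:comm}. So $E_Gf_k$ is tame, and so is $\Pi_Gf_k$ by \eqref{eq:hodge}.

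Next apply $R_t^B$ to $f=g+itDGg$, where $g=R_t^Gf$. Using \eqref{eq:RD} and
$(I-R_t^B)\Pi_B=I-R_t^B$, we obtain
$$
  R_t^B-R_t^G=(I-R_t^B)C_BP(G-B)R_t^G.
$$
The last claim follows from this identity.
\end{proof}

The next lemma lets us pass from one scale to all small scales. Let $Q_0=[0,1)^n$. Call a bounded
function $X(B,G)\ge0$ on $\mA_\kappa\times\mA_\kappa$ \emph{negligible} if $X(B_k,G_k)\to0$ for all
sequences satisfying \eqref{eq:seq}. For a dyadic cube $Q$, put
$X_k(Q)=X(B_k\circ\tau_Q,G_k\circ\tau_Q)$, where $\tau_Q$ is the dilation and translation which maps
$Q_0$ onto $Q$.

\begin{lem}\label{lem:negl}
If $X$ is negligible and $L<\infty$, then
$X_k^*(x):=\sup\{X_k(Q):Q\ni x,\ \ell(Q)\le L\}$ tends to $0$ locally in measure.
\end{lem}

\begin{proof}
Let $d(B,G)=\int|B-G|(1+|y|)^{-n-1}dy$. Arguing by contradiction, we see that for each $\eta>0$
there is $\delta>0$ such that $d\le\delta$ implies $X\le\eta$. It therefore suffices to treat $X=d$.
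For $x$ in a fixed ball and all large $\rho$, we have
$$
  d_k^*(x)\lesssim\mM\big(1_{\{|y|<\rho\}}(B_k-G_k)\big)(x)+L/\rho.
$$
The weak type $(1,1)$ estimate for $\mM$ finishes the proof.
\end{proof}

\begin{prop}\label{prop:quad}
Let $\psi(z)$ be $\psi_0(z)$, or $\psi_0(z)\psi_0(\tau z)$ for a fixed $\tau>0$, and put
$\Theta_t=\psi(tDB_k)-\psi(tDG_k)$. Then $\tb{\Theta_tf_k}\to0$ for every tame sequence in $\mH$.
\end{prop}

\begin{proof}
Constants in this proof may depend on $\tau$. By partial fractions, $\psi(tDB)$ is a polynomial
without constant term in resolvents at scales comparable to $t$. So $\Theta_t$ satisfies the bound in
(F3). From (F2), \eqref{eq:RD} and Lemma~\ref{lem:tame} we have
\begin{gather}
  \tb{\Theta_tf}\lesssim\|f\|,\qquad\|\Theta_t(tDu)\|\lesssim\|u\|,\label{eq:theta}\\
  \|\Theta_{t_k}f_k\|\to0\quad\text{if $(f_k)$ is tame and $(t_k)$ is bounded.}\label{eq:onescale}
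\end{gather}

Let $S_t$ be the averaging operator over the dyadic cubes with $\ell(Q)/2<t\le\ell(Q)$. By (F3),
$\Theta_t$ acts on functions of polynomial growth. Define the matrix $\gamma_t(x)$ by
$\gamma_t(x)w=(\Theta_tw)(x)$ for constant vectors $w$, and put $U_t=\Theta_t-\gamma_tS_t$. As in
\cite[Section 3.2]{AAM2}, off-diagonal bounds and Poincar\'e's inequality give
\begin{equation}\label{eq:ppa}
  \|\gamma_tS_tg\|\lesssim\|S_tg\|,\qquad\|U_tg\|\lesssim t\|\nabla g\|.
\end{equation}
Apply \eqref{eq:theta} to $1_{2Q}w$ and (F3) to $w-1_{2Q}w$. This shows that
$d\mu_k=|\gamma_t(x)|^2\,dx\,dt/t$ is a Carleson measure, uniformly in $k$. By Carleson's lemma,
\begin{equation}\label{eq:carl}
  \tb{\gamma_tS_tf}\lesssim\|f\|.
\end{equation}
We also need the following inequality from \cite[Lemma 5.6]{AKM}, valid for $u\in\dom(D)$:
\begin{equation}\label{eq:mean}
  \Big|\fint_QDu\Big|^2\lesssim\frac1{\ell(Q)}\Big(\fint_Q|u|^2\Big)^{1/2}\Big(\fint_Q|Du|^2\Big)^{1/2}.
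\end{equation}

\smallskip
\emph{Step 1: $\tb{U_tf_k}\to0$ for tame sequences in $\mH$.}
Let $\Delta_s$ be convolution with $s^{-n}\chi(x/s)$. Here $\chi\in C_0^\infty$ is real, radial, of
mean zero, and normalized so that $\int_0^\infty\Delta_s^2\,ds/s=I$. For $g\in\mH$ we claim that
$$
  \|U_t\Delta_{st}g\|\lesssim\min(s^{-1},s^{1/2})\|g\|.
$$
For $s\ge1$ this follows from \eqref{eq:ppa}. For $s<1$, use the Fourier transform to write
$\Delta_{st}g=Du$ with $\|u\|\lesssim st\|g\|$. Then $\|\Theta_tDu\|\lesssim s\|g\|$ by
\eqref{eq:theta}, and $\|S_tDu\|^2\lesssim s\|g\|^2$ by \eqref{eq:mean}. This proves the claim.

It follows that in
$$
  \tb{U_tf_k}\le\int_0^\infty\tb{U_t\Delta_{st}^2f_k}\,\frac{ds}s
$$
the integrand is $\lesssim\min(s^{-1},s^{1/2})\|f_k\|$. By dominated convergence we may fix $s$. Since
$\tb{U_t\Delta_{st}^2f}\lesssim\|f\|$ on all of $L_2$, it suffices to prove
$\tb{U_t\Delta_{st}^2f_k}\to0$ for simple sequences, no longer required to lie in $\mH$. For these,
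$\|\Delta_{st}^2f_k\|^2\lesssim(st)^{-n}$. So we may also restrict to $t\le L$, where $L$ is a fixed
power of $2$.

Let $X(B,G)$ be the supremum of $\int_{Q_0}|\Theta_tg|^2$ over $1/2<t\le1$ and over all $g$ with
$|g(y)|\le(1+|y|)^n$. By (F3) it is bounded, and the part of $g$ outside a large ball contributes
uniformly little. Thus $X$ is negligible by \eqref{eq:onescale}.

Put $g_t=\Delta_{st}^2f_k$. On a dyadic cube $Q$ with $\ell(Q)/2<t\le\ell(Q)$ we have
$U_tg_t=\Theta_t(g_t-\fint_Qg_t)$. Moreover, for all $y\in\R^n$,
$$
  |g_t(y)|\lesssim_s(1+|y-c_Q|/t)^n\inf_Q\mM(\Delta_{st}f_k).
$$
Summing over the cubes and integrating in $t$, we obtain
$$
  \int_0^L\|U_tg_t\|^2\frac{dt}t\lesssim_s\int_{\R^n}X_k^*\,\Gamma_k^2\,dx,\qquad
  \Gamma_k^2:=\int_0^L\big(\mM(\Delta_{st}f_k)\big)^2\frac{dt}t.
$$
The sequence $\Gamma_k$ is bounded in $L_4$, by the Fefferman--Stein and Littlewood--Paley
inequalities. For $t\le L$ the functions $\Delta_{st}f_k$ are supported in a fixed ball, so
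$\Gamma_k(x)\lesssim|x|^{-n}$ for large $|x|$. Hence $(\Gamma_k)$ is tame, and the integral tends to
$0$ by Lemma~\ref{lem:negl}.

\smallskip
\emph{Step 2: test functions.}
We use the test functions of \cite{AAM2}. For a unit vector $w$, choose $u\in C_0^\infty$ with $Du=w$
on $Q_0$ and $\|Du\|\lesssim1$, by cutting off a linear function. Put $b=R^G_\rho Du\in\mH$. Then
$\|b\|\le c_0$, where $c_0\ge1$ is independent of $w$ and $\rho$. Since $b-Du=D(-i\rho Gb)$,
\eqref{eq:mean} gives $|\fint_{Q_0}b-w|^2\lesssim\rho$. Fix $\rho>0$ so that
$|\fint_{Q_0}b-w|\le1/4$. We claim that
$$
  Y(B,G):=\int_0^1\!\int_{Q_0}|\gamma_tS_tb|^2\,\frac{dx\,dt}t
$$
is negligible.

It is bounded by \eqref{eq:carl}. The sequence $b_k=R_\rho^{G_k}Du$ is tame, so by Step 1 it suffices
to show that $\int_0^1\|\Theta_tb_k\|^2\,dt/t\to0$. For fixed $\delta>0$, the integral over
$(\delta,1)$ tends to $0$ by \eqref{eq:onescale}. For $t<\delta$, put $b_k'=R_\rho^{B_k}Du$ and write
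$$
  \Theta_tb_k=\psi(tDB)(b_k-b_k')+\psi(tDB)b_k'-\psi(tDG)b_k.
$$
The first term has $\tb{\cdot}$ norm $\lesssim\|b_k-b_k'\|$, which tends to $0$. The other two have
$L_2$ norm $\lesssim t/\rho$, because $\psi(z)/z$ is bounded. The upper limit of the integral is
therefore $\lesssim\delta^2/\rho^2$. Letting $\delta\to0$ proves the claim.

By rescaling, we have for each $k$ and each dyadic cube $Q$ a function $b_Q$ with
$$
  \fint_Q|b_Q|^2\le c_0^2,\qquad\re\Big(\fint_Qb_Q,w\Big)\ge\frac34,\qquad
  \int_0^{\ell(Q)}\!\!\int_Q|\gamma_tS_tb_Q|^2\frac{dx\,dt}t=Y_k(Q)|Q|.
$$

\smallskip
\emph{Step 3: $\mu_k(Q_1\times(0,\ell(Q_1)])\to0$ for every dyadic cube $Q_1$.}
This uses the stopping time argument of \cite{AHLMT,AKM}. Put $\lambda=3c_0^2$. The \emph{stopping
cubes} of $Q$ are the maximal dyadic $Q'\subset Q$ for which $v=\fint_{Q'}b_Q$ fails one of the
conditions
\begin{equation}\label{eq:good}
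  \re(v,w)\ge1/4,\qquad|v|\le\lambda.
\end{equation}
Let $Z$ be the union of those which fail the first condition. Then
$$
  \tfrac34|Q|\le\tfrac14|Q|+c_0|Q|^{1/2}|Q\setminus Z|^{1/2},
$$
so $|Q\setminus Z|\ge|Q|/(4c_0^2)$. The other stopping cubes have total measure at most
$c_0^2\lambda^{-2}|Q|$. Hence the set $F(Q)$ of points of $Q$ in no stopping cube has
$|F(Q)|\ge|Q|/(8c_0^2)$. Let $\mS$ consist of $Q_1$, its stopping cubes, their stopping cubes, and so
on. The sets $F(Q)$, $Q\in\mS$, are disjoint.

Cover the space of matrices by finitely many cones
$$
  V_\nu=\big\{\gamma:\big|\gamma-|\gamma|\nu\big|\le|\gamma|/(8\lambda)\big\},
$$
where $\nu$ has operator norm $1$. Given $\nu$, choose the unit vector $w$ so that
$|\nu v|\ge|(v,w)|$ for all $v$. Then $|\gamma|\le8|\gamma v|$ whenever $\gamma\in V_\nu$ and $v$
satisfies \eqref{eq:good}.

If $Q'\subset Q_1$ is dyadic and $Q$ is the smallest cube of $\mS$ containing it, then $\fint_{Q'}b_Q$
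satisfies \eqref{eq:good}. Therefore
$$
  \int_0^{\ell(Q_1)}\!\!\int_{Q_1}1_{V_\nu}(\gamma_t)|\gamma_t|^2\frac{dx\,dt}t
  \le64\sum_{Q\in\mS}Y_k(Q)|Q|\le512\,c_0^2\int_{Q_1}Y_k^*\,dx,
$$
where $Y_k^*$ is formed with $L=\ell(Q_1)$. This tends to $0$ by Lemma~\ref{lem:negl}. Now sum over
the cones.

\smallskip
\emph{Step 4: conclusion.}
By Step 1 it remains to show that $\tb{\gamma_tS_tf_k}\to0$. By \eqref{eq:carl} we may take $(f_k)$
simple. Then the range $t>L$ contributes $\lesssim L^{-n}$ to the square of this norm. The range
$t\le L$ contributes at most a constant times the $\mu_k$-measure of finitely many boxes, which tends
to $0$ by Step 3.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hardy}]
Suppose the theorem fails for some $\eta$. Take counterexamples with $\rho=k$ and $\delta=k^{-n-1}$,
and rescale so that $Q=Q_0$. These satisfy \eqref{eq:seq}. It therefore suffices to prove that
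$\|(E_B-E_G)f_k\|\to0$ for tame $(f_k)$.

The sequence $f_k'=f_k-\Pi_Gf_k$ is tame, and $E_Gf_k'=0=PGf_k'$. Hence
$$
  (E_B-E_G)f_k'=E_B\Pi_Bf_k'=E_BC_BP(B-G)f_k'\to0.
$$
So we may assume that $f_k\in\mH$. For $h_k=(E_B-E_G)f_k\in\mH$ we have
$\|h_k\|\approx\tb{Q_t^Bh_k}$, and
$$
  Q_t^Bh_k=(Q_t^BE_B-Q_t^GE_G)f_k-(Q_t^B-Q_t^G)E_Gf_k.
$$
The last term tends to $0$ by Proposition~\ref{prop:quad}, since $E_Gf_k$ is a tame sequence in
$\mH$. For the first term we use the formula
$$
  Q_t^BE_B=\frac12Q_t^B+\frac1\pi\int_0^\infty Q_t^BQ_{\tau t}^B\,\frac{d\tau}\tau,
$$
and the same formula for $G$. By (F2),
$\tb{Q_t^BQ_{\tau t}^Bf}\lesssim\min(\tau,\tau^{-1})^{1/2}\|f\|$. So Minkowski's inequality,
Proposition~\ref{prop:quad} and dominated convergence in $\tau$ complete the proof.
\end{proof}

\section{Boundary value problems with square integrable data}\label{sec:bvp}

We now combine Proposition~\ref{prop:comm} with Theorem~\ref{thm:hardy}. The first step is to express
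well posedness by two lower bounds on the fixed space $L_2$. Let $X$ be Neu or Reg, let $\pi=\pi_X$,
and define $T^1_B,T^2_B:L_2\to L_2\oplus L_2$ by
$$
  T_B^1f=(\pi f,\ f-E_Bf),\qquad T_B^2f=(f-\pi f,\ E_B^*f).
$$

\begin{lem}\label{lem:lower}
Let $B=\hat A$. If $M_X(A)\le M$, then $\|f\|\le2(1+M)\|T_B^jf\|$ for $j=1,2$ and all $f\in L_2$.
Conversely, if $\|f\|\le M'\|T_B^jf\|$ for $j=1,2$ and all $f\in L_2$, then $M_X(A)\le M'$.
\end{lem}

\begin{proof}
Write $E=E_B$ and suppose that $M_X(A)\le M$. Then
$$
  \|f\|\le\|f-Ef\|+M\|\pi Ef\|\le(1+M)\|f-Ef\|+M\|\pi f\|.
$$
Next choose $g\in\ran(E)$ with $\pi g=\pi f$ and $\|g\|\le M\|\pi f\|$. As $\pi$ is an orthogonal
projection,
$$
  \|\pi f\|^2=(\pi f,g)=(E^*f,g)-(f-\pi f,g).
$$
Thus $\|\pi f\|\le M(\|E^*f\|+\|f-\pi f\|)$, which gives the second bound.

Conversely, the bound for $j=1$ gives $\|f\|\le M'\|\pi f\|$ on $\ran(E)$. If $h\in\ran(\pi)$ is
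orthogonal to the closed space $\pi\ran(E)$, then $T_B^2h=0$, and so $h=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Dirichlet case follows from the regularity case by taking adjoints. So let $X$ be Neu or Reg. Put
$B=\hat A$, fix $j\in\{1,2\}$ and write $T_B=T_B^j$. We must bound $T_B$ from below. We use the
preceding sections with $\kappa'$ in place of $\kappa$, and constants may now depend on $M$.

(i) Let $G=\hat A'$, where $A'\in\mA_\kappa$ and $M_X(A')\le M$. The operators $T_G$ and $T_G^*$ are
bounded on $L_s$ for $s\in\mI$, and $T_G^*T_G$ is strictly accretive by Lemma~\ref{lem:lower}. By the
device in Section~\ref{sec:comm}, there are exponents $a<2<p$ in $\mI$ such that the left inverse
$$
  V_G=(T_G^*T_G)^{-1}T_G^*
$$
of $T_G$ is bounded on $L_a$ and on $L_p$. The exponents and bounds depend only on $n,m,\kappa,M$. Fix
$q\in(a,2)$ and put $\omega=1/a-1/q$.

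(ii) Let $\eta>0$, take $\delta$ and $\rho$ from Theorem~\ref{thm:hardy}, and let $Q$ be a cube. Choose
$G=\hat A'$ with $A'=A^{4\rho Q}$. If $\epsilon$ is small enough in terms of $\delta$, then
$\fint_{4\rho Q}|B-G|\le\delta$ by (F1). Hence $1_{4Q}(E_G-E_B)1_{4Q}$ and its adjoint map $L_\infty$ to
$L_1$ with norm $\lesssim\eta|Q|$. They are also bounded on $L_s$, where $s=(1-\omega)q\in(a,q)$.
Interpolation gives
\begin{equation}\label{eq:small}
  \|1_{4Q}(T_G-T_B)1_{4Q}\|_{q\to a}\lesssim\eta^\omega|Q|^{1/a-1/q}.
\end{equation}

(iii) Let $f\in L_2$, $\varphi=\varphi_Q$ and $\tilde\varphi=\varphi_{2Q}$. Since
$\tilde\varphi\varphi=\varphi$, we have $T_G(\varphi f)=u+v$, where
\begin{align*}
  u&=[T_B,\varphi]f+[T_G-T_B,\tilde\varphi](\varphi f),\\
  v&=\varphi T_Bf+\tilde\varphi(T_G-T_B)(\varphi f).
\end{align*}
Thus $f=V_Gu+V_Gv$ on $Q$.

By \eqref{eq:hodge}, Proposition~\ref{prop:comm} applies also to $\pi$. Use its first bound for the
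first term of $u$, and its second bound for the second term. This gives
$$
  \Big(\fint_Q|V_Gu|^p\Big)^{1/p}\lesssim|Q|^{-1/p}\|u\|_p\lesssim\inf_Q\mM_qf^\flat.
$$
Here $f^\flat$ is the sum of $|f|$ and the moduli of finitely many $L_2$-bounded operators applied to
$f$. These operators involve $B$, but neither $Q$ nor $G$. From \eqref{eq:small} we get
$$
  \fint_Q|V_Gv|\lesssim|Q|^{-1/a}\|v\|_a\lesssim\inf_Q\big(\mM_q(T_Bf)+\eta^\omega\mM_qf\big).
$$

(iv) Since $q<2$, the operator $\mM_q$ is bounded on $L_2$. Lemma~\ref{lem:real} with $r=2$ now yields
$$
  \|f\|\le cL^{1-p/2}\Big(\|f\|+L^{p-1}\big(\|T_Bf\|+\eta^\omega\|f\|\big)\Big)
$$
for all $L\ge1$, where $c$ depends only on $n,m,\kappa,M$. Choose first $L$ so that
$cL^{1-p/2}\le1/4$, and then $\eta$ so that $L^{p-1}\eta^\omega\le1$. This fixes $\epsilon$, and we
obtain $\|f\|\le L^{p-1}\|T_Bf\|$. Lemma~\ref{lem:lower} finishes the proof.
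\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
We check that $M_X$ is bounded on each of the three classes within $\mA_\kappa$. As the classes are
closed under adjoints, it suffices to consider Neu and Reg.

For Hermitean $A$, the trace $f$ of $\nabla_{t,x}U$ satisfies the Rellich identity
$(f_0,(Af)_0)=((Af)_\ta,f_\ta)$ \cite[Section 4.1]{AAM}. Hence
$$
  \kappa\|f\|^2\le2|((Af)_0,f_0)|=2|((Af)_\ta,f_\ta)|,
$$
which bounds both constants in terms of $\kappa$. A matrix in class (i) has the form $c\re A$, where
$\re A=(A+A^*)/2\in\mA_\kappa$ and $1\le|c|\le\kappa^{-2}$. The factor $c$ leaves the solutions
unchanged, and only multiplies their conormal derivatives by $c$.

For block matrices the inverse of \eqref{eq:iso} is $2E_{\hat A}$ \cite[Section 4.2]{AAM}, which is
uniformly bounded. The constant matrices in $\mA_\kappa$ form a compact set. On it $M_X$ is finite by
(F5), and locally bounded by Theorem~\ref{thm:main}.

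Theorem~\ref{thm:main} now gives well posedness. For the BMO statement take $A^Q=\fint_QA$. This matrix
lies in $\mA_\kappa$. Indeed, dilating about a Lebesgue point $x$ shows that the constant matrix $A(x)$
lies in $\mA_\kappa$, and the constant matrices in $\mA_\kappa$ form a closed convex set.

Finally, for $0\le s\le1$ the map $A\mapsto(1-s)A+s\re A$ preserves $\mA_\kappa$ and each of the three
classes, and does not increase pointwise distances. So $A$ is joined to $\re A$ by matrices which
satisfy the hypothesis, and $\re A$ is joined to $I$ by Hermitean matrices. The last assertion follows
from (F5).
\end{proof}

\section{Boundary value problems with fractional data}\label{sec:frac}

Here we prove Theorem~\ref{thm:sector}. We place $A$ in an analytic family which is Hermitean on one
edge of a strip, and apply Stein's interpolation method~\cite{St}. Extracting sharp exponents from
analytic dependence on the coefficients is an idea familiar from Astala's work~\cite{As}.

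\subsection{The estimate}
By duality we may assume that $1/2<s<1-\theta/\pi$. Choose $\beta<\pi/2$ so that
$\vartheta:=2\beta(1-s)$ satisfies $\theta<\vartheta<\beta$. With $\im A=(A-A^*)/(2i)$, define
$$
  H_\pm=\frac12\Big(\frac{\re A}{\cos\vartheta}\pm\frac{\im A}{\sin\vartheta}\Big),\qquad
  A(z)=e^zH_++e^{-z}H_-.
$$
The matrices $H_\pm$ are Hermitean, and they are strictly accretive on $\mH$ because
$\tan\theta<\tan\vartheta$. Moreover $A(i\vartheta)=A$. On the strip $0\le\im z\le\beta$, the matrices
$e^{-|\re z|}A(z)$ stay in one class $\mA_{\kappa_1}$, and $|\cosh z|\approx e^{|\re z|}$. Hence
$$
  \Lambda(z)=\Lambda_{A(z)}/\cosh z:\dot H^{1/2}\to\dot H^{-1/2}
$$
and its inverse are bounded on the strip. They are analytic by the Lax--Milgram construction.

Let $u,v$ have Fourier transforms in $C_0^\infty(\R^n\setminus\{0\})$, so that they are good data. For
real $z$ the matrix $A(z)$ is Hermitean. So (F5) and the Rellich identity give
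$\|\Lambda(z)u\|\lesssim\|\nabla u\|$ and $\|\nabla\Lambda(z)^{-1}u\|\lesssim\|u\|$, uniformly for
real $z$.

Put $s(z)=1+iz/(2\beta)$. Its real part is $1$ on the lower edge of the strip and $1/2$ on the upper
edge. The functions
$$
  \big(|\nabla|^{s(z)-1}\Lambda(z)|\nabla|^{-s(z)}u,v\big),\qquad
  \big(|\nabla|^{s(z)}\Lambda(z)^{-1}|\nabla|^{1-s(z)}u,v\big)
$$
are analytic and bounded on the strip, and are $\lesssim\|u\|\|v\|$ on both edges. By the three lines
theorem the same bound holds at $z=i\vartheta$, where $s(z)=s$.

By density, $\Lambda_A$ maps $\dot H^s\cap\dot H^{1/2}$ onto $\dot H^{s-1}\cap\dot H^{-1/2}$, with
$\|\Lambda_Au\|_{\dot H^{s-1}}\approx\|u\|_{\dot H^s}$. This proves the first part of the theorem.

\subsection{Sharpness}
By duality we may assume that $1-\theta/\pi<s<1$. We place the coefficients of \cite{KKPT} in a
re-entrant sector. Choose $\beta\in(\pi/2,\pi)$ so close to $\pi$ that $\lambda:=(\pi/2-\theta)/\beta$
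satisfies $\lambda+1/2<s$. With $\zeta=t+ix$, let
$$
  \Omega=\{|\arg\zeta|<\beta\}=\{t>|x|\cot\beta\},\qquad
  \tilde A=I-k\sgn(x)J,\qquad J=\begin{bmatrix}0&1\\-1&0\end{bmatrix},
$$
where $k=\tan\theta$. The angle of accretivity of $\tilde A$ is $\theta$. Pulling back by
$(t,x)\mapsto(t+|x|\cot\beta,x)$ gives a real $t$-independent matrix $A$ on $\R^2_+$. It is congruent
to $\tilde A$, and so has the same angle.

On $\Omega$ write $\zeta^\lambda(1+\zeta)^{-2}=W+iV$ with $W,V$ real, and put $U=W-k\sgn(x)V$. Since
$V=0$ for $x=0$, both $U$ and $V$ have finite energy. The Cauchy--Riemann equations
$\nabla W=J\nabla V$ give
$$
  \tilde A\nabla U=(1+k^2)J\nabla V,\qquad\tilde A^*\nabla V=-J\nabla U.
$$
The right hand sides are divergence free. So $U$ and $V$ are Lax--Milgram solutions, and their traces
$u(x)$ and $v(x)$ satisfy
$$
  \Lambda_Au=\pm(1+k^2)v',\qquad\Lambda_{A^*}v=\pm u'.
$$

Since $\cos\lambda\beta=k\sin\lambda\beta$, the term of order $|x|^\lambda$ in $u$ at the origin
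vanishes. Together with the decay at infinity, this shows that $u\in H^1(\R)\subset\dot H^s$. On the
other hand, near the origin $v$ differs by a Lipschitz function from $c\sgn(x)|x|^\lambda$, with
$c\ne0$. As $s>\lambda+1/2$,
$$
  \int_0^1\!\!\int_0^1\frac{(x^\lambda+y^\lambda)^2}{(x+y)^{1+2s}}\,dx\,dy=\infty,
$$
and so $v\notin\dot H^s$. Thus $\Lambda_A:\dot H^s\to\dot H^{s-1}$ and
$\Lambda_{A^*}^{-1}:\dot H^{s-1}\to\dot H^s$ are unbounded. This completes the proof of
Theorem~\ref{thm:sector}. \qed

\end{document}
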